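# Almost every integer is the trace of a low-lying geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the windings of closed geodesics of one prescribed length on the modular surface. For every large bound $A$, we count asymptotically the geodesics of trace $t$ whose continued fraction digits are at most $A$, for all $t\le N$ with $O(N^{1-\eta})$ exceptions. For large alphabets this proves the Bourgain–Kontorovich local-global conjecture for traces, with the conjectured multiplicity, on a set of density one. Previously it was not known that a positive proportion of integers occur. We also prove that Sarnak's local Cauchy law for winding numbers holds within almost every single length, up to a necessary correction modulo 12.

## 1. Introduction

Let $\Gamma=\mathrm{SL}_2(\mathbb Z)$. Oriented closed geodesics on $\Gamma\backslash\mathbb H$ correspond to conjugacy classes $C\subset\Gamma$ of trace $t\ge3$. The length of $C$ is $\ell=\ell_t=2\log\frac{t+\sqrt{t^2-4}}2$. Let $\mathcal C(t)$ be the set of classes of trace $t$, and put $H(t)=|\mathcal C(t)|$. Each class contains a product
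$$A_{a_1}\cdots A_{a_{2m}},\qquad A_a=\begin{pmatrix}a&1\\1&0\end{pmatrix},\quad a_i\ge1,$$
unique up to an even cyclic shift. The digits $a_i$ count the successive windings of $C$ about the cusp. The total winding number is the Rademacher symbol
$$\Psi(C)=a_1-a_2+\dots-a_{2m};$$
see [BvE]. By Ghys [Gh], it is also the linking number of $C$ with the trefoil.

### Previous results

**Bounded windings.** Let $\mathcal A\subset\mathbb N$ be finite. Let $\Gamma_{\mathcal A}$ be the semigroup of the products above with digits in $\mathcal A$, and $\delta_{\mathcal A}$ the Hausdorff dimension of the corresponding continued fraction Cantor set. The geodesics coming from $\Gamma_{\mathcal A}$ are called low-lying.

Motivated by McMullen's arithmetic chaos conjecture, Bourgain and Kontorovich [BK18] made the following *local-global conjecture for traces*. If $\delta_{\mathcal A}>1/2$, then every large integer $t$ without a congruence obstruction is the trace of at least $t^{2\delta_{\mathcal A}-1-o(1)}$ elements of $\Gamma_{\mathcal A}$. There are no congruence obstructions when $1,2\in\mathcal A$.

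For $\delta_{\mathcal A}$ close to 1, they proved that the traces have exponent of distribution close to $1/3$, and that infinitely many have at most four prime factors [BK18]. They also produced many low-lying geodesics of fundamental discriminant [BK17]. Lower bounds for the number of traces up to $N$ are due to Bourgain (see [Ko]), and a construction in [KKOS, §5] gives $N^{\delta_{\mathcal A}-o(1)}$ traces for $\mathcal A=\{1,\dots,A\}$. A positive proportion of traces was not known for any finite alphabet; see [KZ].

The analogous problem for a matrix entry is Zaremba's conjecture. There density one was proved in [BK14], and a full proof has been announced [Sh, Zh].

**Total winding.** Sarnak [Sa] (see also [Mo]) showed that, among primitive geodesics of length at most $T$, the proportion with $\Psi=m$ is asymptotic to $3T/(9T^2+\pi^2m^2)$. He also obtained a Cauchy limit law for $\Psi/\ell$. Burrin and von Essen [BvE] extended these results to other Fuchsian groups and proved equidistribution of $\Psi$ in residue classes. Dubno [Du] found a Gaussian law for low-lying geodesics. All of these results average over the length.

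### New results

Let $H_{\mathcal A}(t)$ count the classes in $\mathcal C(t)$ with all digits in $\mathcal A$.

**Theorem A.** *There are absolute constants $A_0,\eta>0$ with the following property. Let $\mathcal A\supset\{1,\dots,A_0\}$ be finite. For all but $O(N^{1-\eta})$ integers $3\le t\le N$,*
$$H_{\mathcal A}(t)=t^{2\delta_{\mathcal A}-2}H(t)\bigl(1+O(t^{-\eta})\bigr)\gg\frac{t^{2\delta_{\mathcal A}-1}}{(\log t)^2}.$$

In particular, almost every integer and almost every prime is a trace of $\Gamma_{\mathcal A}$.

Let $\mathcal C(t,j)$ be the set of $C\in\mathcal C(t)$ with $\Psi(C)\equiv j\pmod{12}$, and put $H(t,j)=|\mathcal C(t,j)|$.

**Theorem B.** *There is $c>0$ such that, for all but $O(N/(\log N)^c)$ integers $3\le t\le N$, uniformly in $m\in\mathbb Z$,*
$$\frac{\#\{C\in\mathcal C(t):\Psi(C)=m\}}{H(t)}=\frac{12H(t,m)}{H(t)}\cdot\frac{3\ell_t}{9\ell_t^2+\pi^2m^2}+O(\ell_t^{-1-c}).$$

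A correction modulo 12 is unavoidable. For example, reduction modulo 2 shows that $\Psi(C)$ is even whenever $t$ is odd.

Summing over $|m|\le\ell_t^{1+c/2}$ shows that the approximation also holds in total variation. Hence, along a set of $t$ of density one, $\pi\Psi/(3\ell_t)$ on $\mathcal C(t)$ tends to the standard Cauchy law, and $\Psi$ equidistributes modulo every fixed integer coprime to 6.

Both theorems rest on a general one. Call the matrices $e=A_aA_b$ *letters*, and let $\Sigma$ be the free semigroup they generate. Write $\|u\|$ for the largest absolute value of an entry of $u$. A *weight* is a function $f:\Sigma\to\mathbb C$ with $f(uv)=f(u)f(v)$. It defines a function on classes. Put
$$[f]=\sup_e|f(e)-1|\,\|e\|^{-\kappa}.$$

**Theorem C.** *There are absolute constants $\kappa,\varepsilon_0,\eta_0>0$ such that, for every weight with $|f|\le1$ and $[f]\le\varepsilon_0$, there is a number $s(f)=1+O([f])$ with*
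$$\sum_{N\le t<2N}\ \sum_{j\bmod 12}\Bigl|\sum_{C\in\mathcal C(t,j)}f(C)-e^{(s(f)-1)\ell_t}H(t,j)\Bigr|\ll N^{2-\eta_0}.$$

We do not treat every trace or the full range $\delta_{\mathcal A}>1/2$, and we do not compute $A_0$.

### Method

Hecke operators act on each $\mathcal C(t)$, and we use them to amplify the constant function. This reduces a question about single traces to a count, over all traces, of pairs consisting of a geodesic and a Hecke neighbour of it. The main work is to show that these two geodesics are nearly independent, uniformly in the degree of the Hecke operator.

The amplification is in the spirit of Duke–Friedlander–Iwaniec [DFI] and of Linnik's ergodic method [ELMV]. We also borrow ideas from congruence transfer operators [BGS], Hensley's perturbation argument [He2], Raney's transducers [Ra], and operator renewal theory [Sg].

Implied constants are absolute unless indicated. The letter $c$ denotes a positive absolute constant that may change. In an expansion such as $1/(s-s_0)+O(B)$, the remainder is understood to be holomorphic.

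## 2. Words and transfer operators

For $u=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Sigma$ we have $\|u\|=a$. Put $u\cdot z=(c+dz)/(a+bz)$. We use the following classical facts.

* **(W1)** A matrix of $\Gamma$ lies in $\Sigma$ exactly when $a>b>0$ and $a>c>0$. (Expand $a/c$ as a continued fraction of even length.)
* **(W2)** We have $\|e\|\ge2$, $\ \|u\|\|v\|\le\|uv\|\le2\|u\|\|v\|$, and $\|u\|\le e^{\ell(u)/2}\le2\|u\|$. There are $O(Y^2)$ words with $\|u\|\le Y$.
* **(W3)** Over any prefix-free or suffix-free set of words, $\sum\|u\|^{-2}\le2$. In the first case the intervals $u\cdot(0,1)$ are disjoint and have length $1/(a(a+b))$. The second case follows by transposition.

Put $\mu(C)=1/k$ if $C$ is the $k$th power of a primitive class. For a function $F$ on classes,
$$\sum_C\mu(C)F(C)=\sum_{m\ge1}\frac1m\sum_{u\text{ with }m\text{ letters}}F(u).\tag{1}$$
Define
$$D(s;F)=\sum_C\mu(C)F(C)\frac{\ell\, e^{-s\ell}}{1-e^{-\ell}}.$$
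For bounded $F$ this converges absolutely when $\Re s>1$.

Let $\mathbb D=\{|z-1|<3/2\}$ and $\mathbb D'=\{|z-1|\le1\}$. Every word maps $\mathbb D$ into $\mathbb D'$. Given a finite-dimensional unitary representation $(\rho,V)$ of $\Gamma$, define operators on the Hardy space $H^2(\mathbb D;V)$ by
$$B_u^sF(z)=(a+bz)^{-2s}\rho(u)^{-1}F(u\cdot z),\qquad \mathcal L_s=\sum_eB_e^s.$$
Then $B_v^sB_u^s=B_{uv}^s$. For bounded $s$, the standard theory [Ma] gives
$$\|B_u^s\|\ll\|u\|^{-2\Re s},\qquad \|B_u^s\|_{\rm tr}\ll(\dim V)\|u\|^{-2\Re s},\qquad \operatorname{tr}B_u^s=\frac{\overline{\operatorname{tr}\rho(u)}\,e^{-s\ell}}{1-e^{-\ell}}.\tag{2}$$
Thus $\det(1-\mathcal L_s)$ is holomorphic for $\Re s>1/2$. By (1), its logarithmic derivative is $D(s;\overline{\operatorname{tr}\rho})$.

For trivial $\rho$, the operator $\mathcal L_s$ is the square of the Gauss–Mayer operator. Near $s=1$, the resolvent $(1-\mathcal L_s)^{-1}$ has only a simple pole at $1$ [Ma]. Its residue is $\Pi_0F=c_0h\int_0^1F$, where $c_0>0$ and $h(z)=1/(1+z)$.

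**Lemma 1.** *There is an absolute $R_1>0$ with the following property. Suppose $\rho$ is trivial on some $\pm\Gamma(q)$, and let $Q_V$ be the orthogonal projection onto $V^\Gamma$. On $|s-1|\le R_1$,*
$$(1-\mathcal L_s)^{-1}=\frac{\Pi_0\otimes Q_V}{s-1}+O(1),\qquad D(s;\overline{\operatorname{tr}\rho})=\frac{\dim V^\Gamma}{s-1}+O(\dim V).$$

*Proof.* We may assume $V^\Gamma=0$. Put $e_0=A_1A_1$, $e_1=A_2A_1$ and $e_2=A_1A_2$. The elements $e_1e_0^{-1}$ and $e_2e_0^{-1}$ generate $\Gamma$. Selberg's $3/16$ theorem, in the form of property $(\tau)$ [Lu, Ch. 4], therefore gives
$$\max_{i=1,2}\|\rho(e_i)^{-1}\xi-\rho(e_0)^{-1}\xi\|\gg\|\xi\|\qquad(\xi\in V).\tag{3}$$

On Lipschitz functions $[0,1]\to V$, put $\mathsf PF=h^{-1}\mathcal L_1(hF)$. Then
$$\mathsf P^mF(x)=\sum_{u\text{ with }m\text{ letters}}p_u(x)\rho(u)^{-1}F(u\cdot x),$$
where $\sum p_u=1$, $p_u\asymp\|u\|^{-2}$ and $|p_u'|\ll p_u$. Hence
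$$\operatorname{Lip}(\mathsf P^mF)\le C_0\|F\|_\infty+4^{-m}\operatorname{Lip}F.$$
Write $u=ve$ and replace $F(u\cdot x)$ by $F(v\cdot0)$. For fixed $v$, each of $e_0,e_1,e_2$ carries a proportion $\gg1$ of $\sum_ep_{ve}(x)$. By (3) and the parallelogram law,
$$\|\mathsf P^mF\|_\infty\le(1-c)\|F\|_\infty+4^{1-m}\operatorname{Lip}F.$$
Here $c$ and $C_0$ do not depend on $m$. So a fixed power of $\mathsf P$ contracts the norm $\|F\|_\infty+\frac c{2C_0}\operatorname{Lip}F$ by the factor $1-c/2$.

Consequently, for a unit vector $F\in H^2$, the function $\mathcal L_1^mF$ is $O(e^{-cm})$ on $[0,1]$. It is $O(1)$ on $\mathbb D$ by (W3). The two-constants theorem makes it exponentially small on $\mathbb D'$. Applying $\mathcal L_1$ once more gives $\|\mathcal L_1^m\|\ll e^{-cm}$.

Thus, for a fixed $m$, we have $\|\mathcal L_s^m\|\le1/2$ on an absolute disc about $1$. This proves the first claim. The second follows from $D=-\operatorname{tr}(\mathcal L_s'(1-\mathcal L_s)^{-1})$. ∎

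## 3. A geodesic and its Hecke neighbours

Let $X_n$ be the set of sublattices of index $n$ in $\mathbb Z^2$. Suppose $\gamma$ preserves $x=g\mathbb Z^2$, where $\det g=n$. Write $\gamma|x$ for the class of $g^{-1}\gamma g\in\Gamma$, which has the same trace as $\gamma$. Define
$$T_nF(\gamma)=\sum_{x\in X_n,\ \gamma x=x}F(\gamma|x).$$

**Proposition 2.** *There are absolute constants $0<R\le1/10$, $\kappa=R/4$, $\varepsilon_0>0$ and $n_0$ such that the following holds. Let $f,f'$ be weights with $[f],[f']\le\varepsilon\le\varepsilon_0$. Let $n=1$, or let $n\ge n_0$ be a product of two distinct primes.*

1. *There is $s_n=s_n(f,f')=1+O(\varepsilon)$ such that*
$$D(s;f\cdot T_nf')=\frac1{s-s_n}+O(n)\qquad(|s-1|\le R).$$
2. *With $s(f):=s_1(f,1)$, we have*
$$s_n(f,f')=s(f)+s(f')-1+O(n^{-c}).$$
3. *If $f\ge0$, then $s(f)$ is the abscissa of convergence of $\sum_{u\in\Sigma}f(u)\|u\|^{-2s}$.*

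For these $n$, the group $\Gamma$ acts transitively on $X_n$, and $|X_n|\ll n$. We use the permutation representation $V=\ell^2(X_n)$.

### Step 1. Synchronizing the two continued fractions

Let $e_*=A_2A_2$, and let $\Sigma_*$ consist of the words whose first and last letters are $e_*$. Such words have $b/a,c/a\in[1/3,1/2]$. By (W1), we can fix a small compact neighbourhood $U$ of the identity in $\mathrm{SL}_2(\mathbb R)$, with $U^{-1}U\cap\Gamma=\{I\}$, such that
$$u\in\Sigma_*,\quad g,g'\in U,\quad u'=g^{-1}ug'\in\Gamma\quad\Longrightarrow\quad u'\in\Sigma,\quad \tfrac12\|u\|\le\|u'\|\le2\|u\|.\tag{4}$$

Let $\Omega_n$ be the set of $g\in\mathrm{SL}_2(\mathbb R)$ with $\sqrt n\,g$ integral. Equidistribution of Hecke points [COU] gives, for smooth $\phi$ supported in $U$,
$$\frac1{|X_n|}\sum_{g\in\Omega_n}\phi(g)=\int\phi\,dg+O(n^{-c}\|\phi\|_{C^k}).\tag{5}$$
Here $k$ is absolute and $\Gamma$ has covolume one. (The normalized Hecke operator has norm $O(n^{-c})$ on mean-zero $L^2$ functions and commutes with invariant derivatives. Now apply Sobolev's inequality.)

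The map $g\mapsto\sqrt n\,g\mathbb Z^2$ injects $\Omega_n\cap U$ into $X_n$. Call its image $S$ and its inverse $x\mapsto g_x$. By (5), $|S|\gg|X_n|$ if $n_0$ is large. For $n=1$ we have $S=X_1$.

A *path* is a pair $(x,u)$ with $x\in X_n$ and $u=e_1\cdots e_m$. It visits the points $x_i=(e_1\cdots e_i)^{-1}x$.

* Position $i$ is *marked* if $x_i\in S$ and $e_i=e_{i+1}=e_*$.
* A *bridge* is a path with $u\in\Sigma_*$ and $x_0,x_m\in S$.
* An *edge* is a bridge with no marked position $0<i<m$.

Cutting at the marks writes every bridge uniquely as a concatenation of edges.

For a bridge from $x$ to $y$, the matrix $u'=g_x^{-1}ug_y$ is integral, so it lies in $\Sigma$ by (4). Put $W(x,u)=f(u)f'(u')$. This is multiplicative under concatenation. For a closed bridge, $u'$ represents $u|x$.

On $H^2(\mathbb D;\ell^2(S))$ define
$$K_s^WF(z,y)=\sum_{\text{edges }(x,u)\text{ ending at }y}W(x,u)(a+bz)^{-2s}F(u\cdot z,x).$$
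Write $K_s$ when $W=1$. Let $k_s$ be the $S\times S$ matrix with entries $\sum_{\text{edges }x\to y}\|u\|^{-2s}$. By (2), $\|K_s\|\ll\|k_{\Re s}\|$.

### Step 2. Long edges are rare, uniformly in $n$

We claim that for an absolute $R>0$,
$$\|k_{1-4R}\|\ll1.\tag{6}$$

For edges with a given starting point, the words $ue_*$ form a prefix-free set. For edges with a given endpoint, the words $e_*u$ form a suffix-free set. By (W3), the row and column sums of $k_1$ are $O(1)$. Hence $\|K_s\|\ll1$ for $1\le s\le2$.

For $\Re s>1$, the operator $G_s=(1-K_s)^{-1}$ is the identity plus a sum over all bridges. Therefore
$$G_s=1+\mathbf 1_S\bigl(B_{e_*}^s+B_{e_*}^s(1-\mathcal L_s)^{-1}B_{e_*}^s\bigr)\mathbf 1_S.$$
By Lemma 1, on $|s-1|\le R_1$,
$$G_s=\frac\Pi{s-1}+G_s^0,\qquad\|G_s^0\|\ll1,\qquad \Pi=(B^1_{e_*}\Pi_0B^1_{e_*})\otimes(\mathbf 1_SQ_V\mathbf 1_S).\tag{7}$$
In the first tensor factor, $B^1_{e_*}$ is the scalar operator. The residue $\Pi$ has rank one and norm $\asymp|S|/|X_n|\asymp1$.

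Let $Q$ be the orthogonal projection onto the range of $\Pi$, and put $Y_s=1-Q+(s-1)Q$. Then $\widetilde G_s=Y_sG_s=\Pi+Y_sG_s^0$ is holomorphic and $O(1)$. For real $s>1$ near $1$,
$$\widetilde G_s^{-1}=(1-K_s)(1-Q)+\frac{(1-K_s)Q}{s-1}.$$
The first term is $O(1)$. Since $\Pi$ has rank one, the second has norm
$$\frac{\|(1-K_s)\Pi\|}{(s-1)\|\Pi\|}=\frac{\|1-(1-K_s)G_s^0\|}{\|\Pi\|}\ll1.$$
By Cauchy's estimate and a Neumann series, $\widetilde G_s^{-1}$ is holomorphic and $O(1)$ on a disc $|s-1|\le5R$. Here $R\le\min(R_1/5,1/10)$ is absolute. So
$$1-K_s=\widetilde G_s^{-1}Y_s\tag{8}$$
continues holomorphically and boundedly to this disc.

Applying $K_s$ to constant functions and evaluating at $z=0$ gives $k_s$. The entries of $k_s$ are Dirichlet series with nonnegative coefficients. By Landau's theorem they converge for $\Re s>1-5R$, and (6) follows.

### Step 3. Proof of parts 1 and 3

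Put $\kappa=R/4$ and $\varepsilon_*=1-2^{-\kappa}$, so that $1+\varepsilon_*\|e\|^\kappa\le\|e\|^\kappa$. For $\varepsilon\le\varepsilon_*$, (W2) and convexity in $\varepsilon$ give
$$|f(u)|\le\|u\|^\kappa,\qquad |f(u)-1|\le\prod_i(1+\varepsilon\|e_i\|^\kappa)-1\le\frac\varepsilon{\varepsilon_*}\|u\|^\kappa.$$
By (4), $|W-1|\ll\varepsilon\|u\|^{2\kappa}$. Hence (2) and (6) give, on $|s-1|\le3R$,
$$\|K_s^W-K_s\|\ll\varepsilon,\qquad\|K_s^W\|_{\rm tr}\ll n.\tag{9}$$

Let $\Delta(s)=\det(1-K_s^W)$. When $W=1$, (8) gives $\Delta(s)=(s-1)/\det\widetilde G_s$, which has exactly one zero.

Let $C_1$ be a large constant. On a circle $|s-1|=\varrho$ with $C_1\varepsilon\le\varrho\le2R$, we have $\|G_s\|\ll1/\varrho$. So $1-K_s-\tau(K_s^W-K_s)$ is invertible there for $0\le\tau\le1$. By the argument principle, $\Delta$ has exactly one zero $s_n$ in $|s-1|\le2R$. It is simple, and $s_n=1+O(\varepsilon)$. Moreover,
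$$\|(1-K_s^W)^{-1}-G_s\|\ll\varepsilon\qquad(|s-1|=2R).\tag{10}$$
By (9) and (10), $\Delta'/\Delta\ll n$ on this circle. The maximum principle gives
$$\frac{\Delta'}\Delta(s)=\frac1{s-s_n}+O(n)\qquad(|s-1|\le2R).\tag{11}$$

For a closed path with $m$ letters, read positions modulo $m$. If it has $k\ge1$ marks, then exactly $k$ of its $m$ rotations begin at a mark. Consequently, for large $\Re s$,
$$-\log\Delta(s)=\sum_{k\ge1}\frac{\operatorname{tr}(K_s^W)^k}k=\sum_{m\ge1}\frac1m\sum_{\substack{(x,u)\text{ closed, with a mark}\\ u\text{ has }m\text{ letters}}}f(u)f'(u|x)\frac{e^{-s\ell}}{1-e^{-\ell}}.$$
By (1), $D(s;f\cdot T_nf')=\Delta'/\Delta+D^0_{f,f'}$, where $D^0_{f,f'}$ is the contribution of the closed paths with no mark.

For $f=f'=1$, the poles in Lemma 1 and (11) cancel. So $D^0_{1,1}$ is holomorphic and $O(n)$ on $|s-1|\le2R$. Its coefficients are nonnegative, so it converges for $\Re s>1-2R$. In general $|f(u)f'(u|x)|\le e^{\kappa\ell}$, whence
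$$|D^0_{f,f'}(s)|\le D^0_{1,1}(\Re s-\kappa)\ll n\qquad(|s-1|\le R).$$
This proves part 1.

If $f\ge0$, Landau's theorem identifies $s(f)$ with the abscissa of convergence of $D(s;f)$. Part 3 follows from (1) and (W2).

### Step 4. The poles converge at a polynomial rate

Now let $n\ge n_0$. Fix a smooth $\psi\ge0$ supported in $U$ with $\psi(I)>0$. Define
$$J_n(s)=\sum_{u\in\Sigma_*}\sum_{u'\in\Sigma}\frac{f(u)f'(u')}{\|u\|^{2s}}\cdot\frac1{|X_n|}\sum_{g\in\Omega_n}\psi(g)\psi(u^{-1}gu').$$
This is a sum over bridges. With $\psi_n(x)=|X_n|^{-1/2}\psi(g_x)$, it equals
$$\bigl\langle\bigl[((1-K_s^W)^{-1}-1)\psi_n\bigr](0),\ \psi_n\bigr\rangle_{\ell^2(S)}.$$
Since $\Delta$ has a simple zero, (10) shows that $(s-s_n)J_n(s)$ is holomorphic and $O(1)$ on $|s-1|\le2R$.

Let $\alpha_n$ be the residue of $J_n$ at $s_n$. When $W=1$, (7) shows that it is a positive constant times $(|X_n|^{-1}\sum_x\psi(g_x))^2$. This is $\gg1$ by (5), for $n_0$ large. By (10), a general $W$ changes the residue by $O(\varepsilon)$. Thus $|\alpha_n|\gg1$ for small $\varepsilon$.

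On the segment $E=[1+R/2,1+R]$, the terms with $\|u\|>Y$ contribute $O(Y^{-R/4})$ in absolute value. To see this, use $|W|\ll\|u\|^{R/2}$ and compare with the series for $W=1$ at $s=1+R/8$. Apply (5) to each of the remaining $O(Y^4)$ pairs $(u,u')$. The test functions have $C^k$ norm $Y^{O(1)}$. Taking $Y$ to be a small power of $n$, we obtain $J_n=J+O(n^{-c})$ on $E$, where
$$J(s)=\sum_{u\in\Sigma_*}\sum_{u'\in\Sigma}\frac{f(u)f'(u')\mathcal I(u,u')}{\|u\|^{2s}},\qquad \mathcal I(u,u')=\int\psi(g)\psi(u^{-1}gu')\,dg.$$
The tail bound passes to $J$ by Fatou's lemma.

For $n'\ge n$, the function $(s-s_n)(s-s_{n'})(J_n-J_{n'})$ is holomorphic and $O(1)$ on $|s-1|\le2R$. It is $O(n^{-c})$ on $E$. By the two-constants theorem it is $O(n^{-c})$ on $|s-1|\le R$, with a smaller $c$. Its value at $s_n$ is $\alpha_n(s_n-s_{n'})$. Therefore the poles have a limit $s_\infty(f,f')$, and
$$s_n=s_\infty+O(n^{-c}).\tag{12}$$
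By Vitali's theorem, $J$ continues meromorphically to $|s-1|<2R$. Since $|\alpha_n|\gg1$, it has exactly one pole there, at $s_\infty$.

### Step 5. Identifying the limit

It remains to prove
$$s_\infty(f,f')=s(f)+s(f')-1.\tag{13}$$

First suppose $f,f'\ge1$. By Landau's theorem, $s_\infty$ is the abscissa of convergence of $J$. We claim that
$$\sum_{\|u\|\le X}f(u)=X^{2s(f)+o(1)}.\tag{14}$$
The upper bound follows from part 3. For the lower bound, let $0<\sigma<s(f)$. By part 3 and the pigeonhole principle, for arbitrarily large $Y$ there is a set of words of equal word length, of norm at most $Y$, and of total weight at least $Y^{2\sigma}$. Its $k$-fold products are distinct, have norm at most $(2Y)^k$, and have total weight at least $Y^{2\sigma k}$. This proves (14).

Next we estimate $\mathcal I$. With $x=b/a$ and $y=c/a$, write
$$u=n^-(y)\operatorname{diag}(a,a^{-1})\,n^+(x),$$
where $n^\pm$ are the upper and lower unipotent matrices. Write $u'$ similarly. The substitution $g=n^-(y)\,h\,n^-(-y')$ gives
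$$u^{-1}gu'=n^+(-x)\begin{pmatrix}h_{11}a'/a&h_{12}/(aa')\\aa'h_{21}&h_{22}a/a'\end{pmatrix}n^+(x').$$
On the support of the integrand, $h$ is bounded, $h_{21}\ll1/(aa')$, and $a'\asymp a$ by (4). So $\mathcal I\ll a^{-2}$, and $\mathcal I=0$ unless $a'\asymp a$.

Conversely, $\mathcal I\gg a^{-2}$ if $|x-x'|$, $|y-y'|$ and $|a'/a-1|$ are at most a small fixed $\beta$. Indeed, we may integrate over the $h$ within $\beta$ of $I$ that satisfy $|h_{21}|\le\beta/(aa')$.

Fix a power $v$ of $e_*$ so long that all words beginning and ending with $v$ have the same $x$ and $y$ to within $\beta$. The norm of $\tilde u=vuA_jA_1v$ is an increasing affine function of $j\ge1$. Its slope and initial value are $O(\|u\|)$. Hence, if $\|u\|\le cX$, we can choose $j$ with $X\le\|\tilde u\|\le(1+\beta)X$. The map $u\mapsto\tilde u$ is injective and decreases neither $f$ nor $f'$.

Together with (14), these bounds give
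$$\sum_{\substack{u\in\Sigma_*\\X\le\|u\|<2X}}\ \sum_{u'\in\Sigma}f(u)f'(u')\mathcal I(u,u')=X^{2s(f)+2s(f')-2+o(1)}.$$
This proves (13) for $f,f'\ge1$.

For general $f$, write $f-1=\phi_1-\phi_2+i\phi_3-i\phi_4$ on letters, with $0\le\phi_j\le|f-1|$. For $|z_j|<2$, define a weight by $f_z(e)=1+\sum z_j\phi_j(e)$. Define $f'_{z'}$ in the same way. Since $[f_z]\le8[f]$, Steps 3 and 4 apply to these weights after decreasing $\varepsilon_0$.

The number $s_n(f_z,f'_{z'})$ is a simple zero of a holomorphic family of determinants, so it is holomorphic in $(z,z')$. By (12), so is $s_\infty$. Identity (13) holds when all the parameters are positive, hence throughout the polydisc. Taking $z=z'=(1,-1,i,-i)$ completes the proof of Proposition 2. ∎

## 4. Amplification and the proof of Theorem C

Let $N$ be large and put $L=2\log N$. Define
$$\varphi(x)=e^{-x^2/4L}\Bigl(\frac{\sin(Rx/8)}{Rx/8}\Bigr)^2,\qquad\Phi(z)=\int_{\mathbb R}\varphi(x-L)e^{zx}\,dx,$$
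$$M(F)=\sum_C\mu(C)F(C)\frac{\ell\,\varphi(\ell-L)}{e^\ell-1}.$$
Then $\Phi(0)\ll1$, and $\Phi'(z)\ll L^2$ for $-1\le\Re z\le0$.

**Lemma 3.** *Let $|F|\le B$ and $0<\beta\le R/2$. Suppose $D(1+z;F)$ is meromorphic on the rectangle $-\beta\le\Re z\le R^2/100$, $|\Im z|\le R/2$, and is $O(B)$ on its boundary. Then*
$$M(F)=\sum\operatorname{Res}\bigl(D(1+z;F)\Phi(z)\bigr)+O\bigl(BN^{-c}+BL^{1/2}N^{-\beta}\bigr),$$
*where the sum is over the poles in the rectangle.*

*Proof.* The second factor of $\varphi$ is the Fourier transform of a probability measure on $[-R/4,R/4]$. Hence
$$|\Phi(\sigma+iy)|\le2\sqrt{\pi L}\,\exp\bigl(L(\sigma+\sigma^2-(|y|-R/4)_+^2)\bigr).$$
Mellin inversion gives $M(F)=\frac1{2\pi i}\int D(1+z;F)\Phi(z)\,dz$ along $\Re z=R^2/100$. Move the part with $|\Im z|\le R/2$ across the rectangle. On the left side, $\Phi\ll L^{1/2}N^{-\beta}$. Over the rest of the new contour, the integral of $|\Phi|$ is $O(L^{1/2}e^{-R^2L/25})$. ∎

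**Lemma 4 (amplification).** *There is $c_1>0$ with the following property. Let $2\le P\le N^{c_1}$, let $\mathcal P$ be a set of at least two primes in $[P,2P]$, and let $w$ be a function on classes with $|w|\le2$. Then*
$$\sum_{N\le t<2N}\Bigl|\sum_{C\in\mathcal C(t)}w(C)\Bigr|\ll\frac{N^2}L\Bigl(\frac1{|\mathcal P|}+\max_{p\ne p'\in\mathcal P}\bigl|M(w\cdot T_{pp'}\bar w)\bigr|\Bigr)^{1/2}.$$
*If all $p\in\mathcal P$ are $1\bmod12$, the same bound holds with the outer sum taken over all the sets $\mathcal C(t,j)$.*

*Proof.* Use the positive semidefinite form $\langle F,F'\rangle=M(F\overline{F'})$.

We first show that $T_p$ is self-adjoint. Take $\gamma\in C$ and $\gamma'\in C'$. Let $\mathcal N(C,C')$ count the integral matrices $g$ with $\det g=p$ and $\gamma g=g\gamma'$, modulo right multiplication by $\pm\langle\gamma'\rangle$. This group has index $1/\mu(C')$ in the centralizer of $\gamma'$. So exactly $\mu(C')\mathcal N(C,C')$ lattices $x\in X_p$ satisfy $\gamma x=x$ and $\gamma|x=C'$. The map $g\mapsto pg^{-1}$ shows that $\mathcal N$ is symmetric, which gives self-adjointness. Also $T_pT_{p'}=T_{pp'}$ for $p\ne p'$, by uniqueness of the intermediate lattice.

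The function $\nu_p=T_p1$ is the character of $\ell^2(X_p)$. The group $\Gamma$ has two orbits on $X_p\times X_p$, and one on $X_p\times X_{p'}$ when $p\neq p'$. For small $c_1$, Lemmas 1 and 3 therefore give
$$M(1)\ll1,\qquad M(\nu_p^2)\ll1,\qquad M\bigl((\nu_p-1)(\nu_{p'}-1)\bigr)\ll P^2N^{-c}\ll P^{-1}.$$
Put $\mathcal T=\sum_{p\in\mathcal P}T_p$. Since $|T_pw|\le2\nu_p$, we obtain
$$\bigl\|\mathcal T1-|\mathcal P|\bigr\|^2\ll|\mathcal P|,\qquad\|\mathcal Tw\|^2\ll|\mathcal P|+|\mathcal P|^2\max_{p\ne p'}|M(w\cdot T_{pp'}\bar w)|.\tag{15}$$

Let $b$ be a function of the trace with $|b|\le1$. Then $\mathcal Tb=b\,\mathcal T1$, so
$$|\mathcal P|\langle w,b\rangle=\langle\mathcal Tw,b\rangle-\bigl\langle w,\ b(\mathcal T1-|\mathcal P|)\bigr\rangle.$$
Bound the right side by Cauchy–Schwarz and (15).

Choose $b$ to vanish unless $N\le t<2N$, and there to be the phase of $\sum_{\mathcal C(t)}\mu w$. In this range $\ell\varphi(\ell-L)/(e^\ell-1)\asymp L/N^2$. This proves the claim with $\mu w$ on the left in place of $w$. By (W2), only $O(N)$ classes of trace below $2N$ are imprimitive, so $\mu$ may be dropped.

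Finally, $A_aA_b=n^+(a)n^-(b)$. So $\Psi\bmod12$ is the abelianization map $\Gamma\to\mathbb Z/12$, which factors through $\mathrm{SL}_2(\mathbb Z/12)$. It is therefore preserved by $\gamma\mapsto\gamma|x$ when $p\equiv1\pmod{12}$. In that case $b$ may also depend on $\Psi\bmod12$. ∎

*Proof of Theorem C.* Put $\alpha=s(f)-1$. Since $|f|\le1$, we have $\Re\alpha\le0$. Take $w=f-e^{\alpha\ell}$. Hecke operators commute with multiplication by functions of $\ell$, so
$$w\cdot T_n\bar w=f\,T_n\bar f-e^{\alpha\ell}T_n\bar f-e^{\bar\alpha\ell}f\,T_n1+e^{(\alpha+\bar\alpha)\ell}T_n1.$$
Let $n=pp'$ and let $\varepsilon_0$ be small. By Proposition 2, the Dirichlet series of each of these four terms is $1/(s-s^*)+O(n)$ on $|s-1|\le3R/4$. The four poles $s^*$ are
$$s_n(f,\bar f),\qquad s_n(1,\bar f)+\alpha,\qquad s_n(f,1)+\bar\alpha,\qquad1+\alpha+\bar\alpha.$$
They lie within $R/4$ of $1$. They have real part at most $1$, because the four functions are bounded.

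Since $s(1)=1$ and $s(\bar f)=\overline{s(f)}$, part 2 of Proposition 2 shows that each pole equals $1+2\Re\alpha+O(n^{-c})$. The four residues in Lemma 3, with $\beta=R/2$, therefore cancel up to $O(L^2n^{-c})$. Hence
$$M(w\cdot T_n\bar w)\ll L^2n^{-c}+nN^{-c}.$$
Apply Lemma 4, with $P$ a sufficiently small fixed power of $N$ and $\mathcal P$ the set of primes $1\bmod12$ in $[P,2P]$. ∎

## 5. Proof of Theorem A

We first show that, for all but $O(N^{1/2})$ integers $t\in[N,2N)$,
$$H(t)\gg\frac N{\log N\,(\log\log N)^2}.\tag{16}$$
The number $H(t)$ is at least the narrow class number of the discriminant $t^2-4$. Let $\chi$ be the primitive character of $\mathbb Q(\sqrt{t^2-4})$. The class number formula gives
$$H(t)\gg\frac{t\,L(1,\chi)}{\log t\,\log\log t}.$$
By [GS, Prop. 2.2], all but $Q^{1/5+o(1)}$ primitive characters of conductor at most $Q$ satisfy
$$L(1,\chi)\sim\prod_{p\le(\log Q)^{10}}(1-\chi(p)/p)^{-1}.$$
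For these, $|L(1,\chi)|\gg1/\log\log Q$. Take $Q=4N^2$. Each field arises from $O(\log N)$ values of $t$, since $e^{\ell_t/2}$ is a power of its fundamental unit. This proves (16).

Now let $f$ be the indicator function of $\Gamma_{\mathcal A}$. It is a weight, and $[f]\le A_0^{-\kappa}$. The number of elements of $\Gamma_{\mathcal A}$ of norm at most $X$ is $\asymp_{\mathcal A}X^{2\delta_{\mathcal A}}$ [He1]. So $s(f)=\delta_{\mathcal A}$ by part 3 of Proposition 2.

We may assume $\eta_0\le1$. Choose $A_0$ so large that $[f]\le\varepsilon_0$ and $2-2\delta_{\mathcal A}\le\eta_0/4$. By Theorem C, all but $O(N^{1-\eta_0/4})$ integers $t\in[N,2N)$ satisfy both (16) and
$$\bigl|H_{\mathcal A}(t)-e^{(\delta_{\mathcal A}-1)\ell_t}H(t)\bigr|\le N^{1-3\eta_0/4}.$$
For these $t$ the main term is $\gg N^{1-\eta_0/2}$. Also $e^{\ell_t}=t^2(1+O(t^{-2}))$. Summing over dyadic ranges proves Theorem A with $\eta=\eta_0/4$. ∎

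## 6. Proof of Theorem B

Let $f_r=e^{2\pi ir\Psi}$. This is a weight, and $[f_r]\ll|r|^\kappa$. For each fixed small $r$, the twisted prime geodesic theorem [Sa, Mo, BvE] gives
$$\sum_{C\text{ primitive},\ \ell\le T}f_r(C)\,\ell=\frac{e^{(1-6|r|)T}}{1-6|r|}+O_r(e^{(1-c)T}).$$
So $D(s;f_r)$ has a pole at $1-6|r|$. Hence, for a small absolute $r_0<1/24$,
$$s(f_r)=1-6|r|\qquad(|r|\le r_0).\tag{17}$$
Theorem C handles these frequencies. The others require a spectral gap for characters of $\Gamma_0(n)$.

### Characters of $\Gamma_0(n)$

Let $n\ge n_0$ be a product of two distinct odd primes, and put $g=\operatorname{diag}(1,n)$. The Rademacher symbol is a class function on all of $\Gamma$. Its defect $\Psi(\gamma\gamma')-\Psi(\gamma)-\Psi(\gamma')$ depends only on the signs of the three traces and the three lower left entries [RG, Ch. 4]. Hence
$$\omega_n(\gamma)=\Psi(\gamma)-\Psi(g^{-1}\gamma g)$$
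is a homomorphism $\Gamma_0(n)\to\mathbb Z$. Put $\chi_r=e^{2\pi ir\omega_n}$. Let $\lambda_n(r)$ be the minimum of $1/4$ and the bottom of the Laplace spectrum on $L^2(\Gamma_0(n)\backslash\mathbb H,\chi_r)$.

The function $f_r\,T_nf_{-r}$ is the character of the representation of $\Gamma$ induced from $\chi_r$. Therefore $D(s;f_r\,T_nf_{-r})=Z'(s)/Z(s)$, where $Z$ is the Selberg zeta function of $(\Gamma_0(n),\chi_r)$. The spectrum below $1/4$ is discrete. The zeros of $Z$ in $\Re s>1/2$ are exactly the $s\in(1/2,1]$ for which $s(1-s)$ is an eigenvalue [Hej, Ve].

By §2, $Z$ is also a determinant $\det(1-\mathcal L_s)$. So $\log|Z|\le O(n)$ on bounded subsets of $\Re s\ge3/4$, and $|\log Z|\ll n$ on $\Re s=2$. Suppose $\lambda=\lambda_n(r)>0$. Then $Z$ has no zeros in $\Re s>1-\lambda$. The Borel–Carathéodory inequality, on discs centred on $\Re s=2$, gives $Z'/Z\ll n\lambda^{-2}$ on the rectangle of Lemma 3 with $\beta=R\lambda$. Thus
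$$M(f_r\,T_nf_{-r})\ll n\lambda^{-2}\bigl(N^{-c}+L^{1/2}N^{-R\lambda}\bigr).\tag{18}$$

**Lemma 5.** *The following hold uniformly in $n$.*

1. *For $|r|\le r_0$, we have $c|r|-O(n^{-c})\le\lambda_n(r)\ll|r|^\kappa$.*
2. *For all $r,r'$, we have $\lambda_n(r+r')\ll\lambda_n(r)+\lambda_n(r')$.*
3. *If $b\nmid12$, there is a unit $x\bmod b$ such that $\lambda_n(a/b)\gg_bn^{-2}$ whenever $(a,b)=1$ and both prime factors of $n$ are $x\bmod b$.*

*Proof.* (1) By Proposition 2, $s_n=s_n(f_r,f_{-r})$ is the only zero of $Z$ in $|s-1|\le R$. So $\lambda_n(r)=s_n(1-s_n)$. By Proposition 2 and (17), $1-s_n$ is both $O(|r|^\kappa)$ and $12|r|+O(n^{-c})$.

(2) We may assume that both terms on the right are small. Let $F,F'$ be corresponding eigenfunctions, of norm one for the probability measure on $\Gamma_0(n)\backslash\mathbb H$. The functions $|F|$ and $|F'|$ are $\Gamma_0(n)$-invariant and have small Dirichlet energy. By Selberg's $3/16$ theorem, both are close to $1$ in $L^2$.

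The function $FF'/\max(|F|,|F'|)$ transforms by $\chi_{r+r'}$. Its modulus is $\min(|F|,|F'|)$, so its norm is at least $1/2$. It is a Lipschitz function of $(F,F')$, so its energy is $O(\lambda_n(r)+\lambda_n(r'))$.

(3) It suffices to show that $\chi_{a/b}$ is nontrivial. An eigenfunction for $\chi_{a/b}$ is then a nonconstant eigenfunction on a connected cover of $\Gamma\backslash\mathbb H$ of degree $O_b(n)$. Its eigenvalue is $\gg_bn^{-2}$, by the Poincaré inequality along chains of adjacent fundamental domains.

If $b\nmid24$, choose $x$ with $x^2\not\equiv1\pmod b$. Then $\omega_n\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)=1-n\not\equiv0\pmod b$.

Otherwise $b\in\{8,24\}$. Take $x=1$, so that $n\equiv1\pmod8$. Choose $\gamma$ with bottom row $(n,d)$, where the Jacobi symbol $(\frac dn)$ equals $-1$. The formula for $\Psi$ in terms of Dedekind sums gives
$$n\,\omega_n(\gamma)=(1-n)\operatorname{tr}\gamma-12n\,\mathsf s(d,n).$$
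Dedekind's congruence $12n\,\mathsf s(d,n)\equiv n+1-2(\frac dn)\pmod8$ [RG, Ch. 3] now gives $\omega_n(\gamma)\equiv4\pmod8$. ∎

### The remaining frequencies

Let $\mathfrak m$ be the set of $r\in\mathbb R/\mathbb Z$ at distance at least $r_0$ from $\frac1{12}\mathbb Z$. Put $\tau=\kappa/60$ and
$$\mathcal E(r)=\sum_{N\le t<2N}\Bigl|\sum_{C\in\mathcal C(t)}f_r(C)\Bigr|.$$
We claim that
$$\int_{\mathfrak m}\mathcal E(r)\,dr\ll N^2L^{-2-\tau}.\tag{19}$$
Given $r\in\mathfrak m$, Dirichlet's theorem provides coprime $a,b$ with $1\le b\le\lceil1/r_0\rceil$ and $|br-a|\le r_0$.

*Case 1: $|br-a|\ge L^{\tau-1}$.* Use all the primes in $[P,2P]$, with $P$ a sufficiently large fixed power of $L$. For $n=pp'$, parts 1 and 2 of Lemma 5 give
$$\lambda_n(r)\gg\lambda_n(br-a)\gg L^{\tau-1}.$$
The right side of (18) is then smaller than any power of $1/L$. Lemma 4 gives $\mathcal E(r)\ll N^2L^{-3}$.

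*Case 2: $|br-a|<L^{\tau-1}$.* Since $r\in\mathfrak m$, we have $b\nmid12$ for large $N$. Take $P=L^{\kappa/10}$, and use the primes in $[P,2P]$ lying in the class $x\bmod b$ of Lemma 5. Then
$$\lambda_n(a/b)\gg L^{-2\kappa/5},\qquad\lambda_n(a/b-r)\ll L^{-\kappa/2}.$$
So $\lambda_n(r)\gg L^{-2\kappa/5}$ by part 2 of Lemma 5. Now (18) and Lemma 4 give $\mathcal E(r)\ll N^2L^{-1-2\tau}$.

The frequencies in Case 2 have measure $O(L^{\tau-1})$. This proves (19).

### Fourier inversion

For every $m\in\mathbb Z$,
$$\#\{C\in\mathcal C(t):\Psi(C)=m\}=12\int_{-1/24}^{1/24}e^{-2\pi irm}\sum_{C\in\mathcal C(t,m)}f_r(C)\,dr.$$
For $r_0\le|r|\le1/24$, bound the inner sum by $\frac1{12}\sum_{k\bmod12}\bigl|\sum_{\mathcal C(t)}f_{r+k/12}\bigr|$ and use (19). For $|r|\le r_0$, use Theorem C and (17), together with
$$\int_{-r_0}^{r_0}e^{-6|r|\ell-2\pi irm}\,dr=\frac{3\ell}{9\ell^2+\pi^2m^2}+O(e^{-6r_0\ell}).$$
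We obtain
$$\sum_{N\le t<2N}\ \sup_{m}\Bigl|\#\{C\in\mathcal C(t):\Psi(C)=m\}-12H(t,m)\frac{3\ell_t}{9\ell_t^2+\pi^2m^2}\Bigr|\ll\frac{N^2}{L^{2+\tau}}.$$
By (16), the supremum is at most $H(t)\ell_t^{-1-\tau/3}$ for all but $O(NL^{-\tau/3})$ of these $t$. Summing over dyadic ranges proves Theorem B. ∎
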